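# Mutually Orthogonal Latin Squares of Every Large Order: The Exponent 1/5

Claude

*Autonomous unpublished manuscript*

*Abstract*—Let $N(n)$ be the maximum number of mutually orthogonal Latin squares of order $n$. We prove that $N(n)\ge n^{1/5-\varepsilon}$ for every $\varepsilon>0$ and all sufficiently large $n$. The best exponent known previously was $1/14.3$, and dates from 1985. The squares are assembled by placing small optimal codes on the blocks of a design. The small codes come from a direct construction with twisted cubics, and a sieve argument shows that they can be combined to reach every large order.

## I. INTRODUCTION

Mutually orthogonal Latin squares (MOLS) have been studied since Euler. They enter most recursive constructions of block designs, and they give permutation codes for powerline communication [2]. A basic problem is to determine how fast $N(n)$, the maximum number of MOLS of order $n$, must grow.

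Bose, Shrikhande, and Parker [3] showed that $N(n)\ge2$ for $n>6$. Chowla, Erdős, and Straus [4] then proved that $N(n)\gg n^{1/91}$. The exponent was raised to any number below $1/42$ by Rogers [5], to $1/17$ by Wilson [6], to $1/14.8$ by Beth [7], and to $1/14.3$ by Lu [8]. To our knowledge Lu's bound has not been improved (see [9]), although progress continues for individual orders [10]. Erdős asked whether $N(n)\gg n^{1/2}$ [11].

A *transversal design* $\mathrm{TD}(k,n)$ consists of $k$ disjoint *groups* of $n$ *points* each, and a collection of *blocks*. Every block has one point in each group, and any two points in different groups lie in exactly one block. Such a design exists if and only if $N(n)\ge k-2$. Its blocks form an $n$-ary code of length $k$, distance $k-1$, and size $n^2$, which is optimal by the Singleton bound.

Chee, Ling, Ling, and Shen [1] obtained optimal constant-composition codes by placing short optimal codes on the blocks of a pairwise balanced or group divisible design. Optimality is inherited because each pair of coordinates is handled by exactly one block. We apply this principle to the alphabet of a code instead of its coordinates. In that form it is classical [3], [6], [12], and its reach depends on the supply of small ingredients. The bounds of [6]–[8] take their ingredients from direct products of finite fields.

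In this paper, we construct a much larger supply of ingredients and deduce that

$$N(n)\ge n^{1/5-\varepsilon}$$

for all sufficiently large $n$. This nearly triples the known exponent. It does not answer the question of Erdős, which remains open.

## II. HOLES AND RECURSIVE CONSTRUCTIONS

We write $[n]=\{1,\ldots,n\}$. An integer is *$y$-rough* if it has no prime factor less than $y$. A *pair* of points always means two points in different groups.

An *incomplete transversal design* $\mathrm{ITD}(k;n,u)$ is defined like a $\mathrm{TD}(k,n)$, except that $u$ points of each group are set aside to form the *hole*. Pairs inside the hole lie in no block, and all other pairs lie in exactly one. Thus an $\mathrm{ITD}(k;n,0)$ is a $\mathrm{TD}(k,n)$. We use two operations:

i) filling the hole of an $\mathrm{ITD}(k;n,u)$ with a $\mathrm{TD}(k,u)$ gives a $\mathrm{TD}(k,n)$;

ii) deleting the blocks of a subdesign $\mathrm{TD}(k,w)$ from a $\mathrm{TD}(k,n)$ gives an $\mathrm{ITD}(k;n,w)$.

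*Lemma 1 (MacNeish [13]):* If the positive integer $n$ is $k$-rough, then there is a $\mathrm{TD}(k+1,n)$, and hence a $\mathrm{TD}(k,n)$.

The next result plays the role that [1, Theorem 2] plays for constant-composition codes.

*Theorem 1 (Wilson [6], Brouwer and van Rees [12]):* Suppose there are a $\mathrm{TD}(k+1,t)$ and, for each $j\in[t]$, an $\mathrm{ITD}(k;m+a_j,a_j)$. Let $u=a_1+\cdots+a_t$. If there is a $\mathrm{TD}(k,u)$, then there is a $\mathrm{TD}(k,mt+u)$.

*Proof:* Let the $\mathrm{TD}(k+1,t)$ have groups $G_0=[t],G_1,\ldots,G_k$. Let $W$ be a disjoint union of sets $W_j$ of sizes $a_j$. The $i$th new group is $(G_i\times[m])\cup(\{i\}\times W)$, the union being disjoint. For each block $\{j,b_1,\ldots,b_k\}$, place an $\mathrm{ITD}(k;m+a_j,a_j)$ on the sets $(\{b_i\}\times[m])\cup(\{i\}\times W_j)$, with hole $[k]\times W_j$.

A pair not inside $[k]\times W$ determines a unique block of the $\mathrm{TD}(k+1,t)$, so it is covered exactly once. No pair inside $[k]\times W$ is covered. Fill this hole with the $\mathrm{TD}(k,u)$. □

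We call the $a_j$ *weights*. We shall apply Theorem 1 with $t$ near $k$, and with $m$ and $u$ near $k^4$.

## III. INGREDIENT DESIGNS

### A. A Construction From Twisted Cubics

For an odd prime power $q$, define $h(q)=(q-1)/2$ and

$$R_q=\{(A,B)\in\mathbb F_q^2:\ 4B-3A^2\text{ is a nonzero square}\}.$$

Then $|R_q|=qh(q)$.

Take one copy of $\mathbb F_q^2$ as a group for each $x\in\mathbb F_q$. The *slope* of a pair with entries $P$ in group $x$ and $P'$ in group $y$ is $(P-P')/(x-y)$. A *line* of slope $\alpha\in\mathbb F_q^2$ is a block whose entry in group $x$ is $v+x\alpha$, for some fixed $v\in\mathbb F_q^2$. The lines of slope $\alpha$ cover exactly the pairs of slope $\alpha$, once each. So the lines form a $\mathrm{TD}(q,q^2)$.

Let $S\subset\mathbb F_q^*$ contain exactly one of $c,-c$ for each $c\neq0$. Adjoin to each group $h(q)$ *infinite* points $\infty_c$, $c\in S$, and call the other points *finite*. The use of such a half-system of multipliers is familiar from difference families [14].

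*Lemma 2:* There is a collection $\mathcal C_q$ of blocks that covers each of the following pairs exactly once, and covers no other pair:

i) the pairs of finite points whose slope is in $R_q$;

ii) the pairs consisting of a finite point and an infinite point.

*Proof:* For $c\in S$, $a\in\mathbb F_q$, and $v\in\mathbb F_q^2$, take the block whose entry in group $a$ is $\infty_c$ and whose entry in group $x\ne a$ is

$$v+\big(c(x-a)^2,\ c^2(x-a)^3\big).\tag{1}$$

Call these blocks *cubics*. Let $\mathcal C_q$ consist of the cubics and all lines with slopes $(b,b^2)$, $b\in\mathbb F_q^*$.

No block has two infinite points. A block containing $\infty_c$ in group $a$ is a cubic with these parameters, and a finite point in another group determines $v$. This proves ii).

Now fix groups $x\ne y$, and let $\delta=x-y$. The slope of the curve (1) between $x$ and $y$ is $(A,B)$, where

$$A=c(x+y-2a),\qquad B=c^2\big((x-a)^2+(x-a)(y-a)+(y-a)^2\big).$$

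These satisfy

$$4B-3A^2=c^2\delta^2.$$

Given $(A,B)\in R_q$, this equation determines $c\in S$, and then $A$ determines $a$. So $(c,a)\mapsto(A,B)$ is a bijection from $S\times\mathbb F_q$ onto $R_q$.

A cubic has finite entries in both groups unless $a\in\{x,y\}$. For these two values of $a$, the slopes are $(\mp c\delta,c^2\delta^2)$. As $c$ runs through $S$, they run through all $(b,b^2)$ with $b\neq0$. Since $v$ is arbitrary, the cubics cover every finite pair with any other slope in $R_q$ exactly once. The lines in $\mathcal C_q$ cover the remaining slopes $(b,b^2)$. □

Adding the lines with slopes outside $R_q$ gives the following.

*Corollary 1:* For every odd prime power $q$, there is an $\mathrm{ITD}(q;q^2+h(q),h(q))$.

For example, $q=47$ and a $\mathrm{TD}(24,23)$ give $N(2232)\ge22$.

### B. Holes of Arbitrary Order

Two copies of Lemma 2, over different fields, can be used together.

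*Theorem 2:* Let $p,q\ge k$ be odd primes with $q\equiv2\pmod3$ and $\gcd(h(p),h(q))=1$. For every integer $u$ with

$$h(p)h(q)\le u\le h(p)\,q(q-1),$$

there is an $\mathrm{ITD}(k;p^2q^2+u,u)$ having a subdesign $\mathrm{TD}(k,w)$ for each $w\in\{1,p,q,p^2,p^2q\}$.

*Proof:* Choose distinct $x_1,\ldots,x_k\in\mathbb F_p$ and distinct $y_1,\ldots,y_k\in\mathbb F_q$. Start with the $\mathrm{TD}(k,p^2q^2)$ whose groups are copies of $\mathbb F_p^2\times\mathbb F_q^2$ and whose blocks have $i$th entry

$$(v+x_i\alpha,\ v'+y_i\beta).$$

Such a block, and each pair in it, has slope $(\alpha,\beta)$.

Let $\Lambda=\mathbb F_q\times\{0\}$. Since $-3$ is a nonsquare modulo $q$, we have $\Lambda\cap R_q=\varnothing$.

Write $u=jh(p)+j'h(q)$ with $0\le j'<h(p)$. Then $0\le j\le q^2-q$. Choose a set $U'\subseteq\mathbb F_q^2\setminus\Lambda$ of size $j$, and a set $U\subseteq\mathbb F_p^2\setminus R_p$ of size $j'$. The sets of slopes

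$$R_p\times\{\beta\}\quad(\beta\in U'),\qquad\{\alpha\}\times R_q\quad(\alpha\in U)$$

are pairwise disjoint. Delete all blocks with these slopes.

For each $\beta\in U'$, adjoin $h(p)$ points $\infty_{c,\beta}$ to every group. For each $C\in\mathcal C_p$ and $v'\in\mathbb F_q^2$, add the block whose $i$th entry is

- $(P,v'+y_i\beta)$, if $C$ has the finite entry $P$ in group $x_i$;
- $\infty_{c,\beta}$, if $C$ has the entry $\infty_c$ in group $x_i$.

By Lemma 2, these blocks cover once each pair with slope in $R_p\times\{\beta\}$, and each pair joining a point $\infty_{c,\beta}$ to a finite point. They cover nothing else. Do the same for each $\alpha\in U$, using $\mathcal C_q$ and $h(q)$ further new points per group. The result is an ITD with a hole of order $jh(p)+j'h(q)=u$.

No block with slope in $\mathbb F_p^2\times\Lambda$ was deleted. Let $V_1$ and $V_2$ be subspaces of $\mathbb F_p^2$ and $\Lambda$. The blocks with $v,\alpha\in V_1$ and $v',\beta\in V_2$ form a subdesign of order $|V_1||V_2|$. This gives all the stated orders. □

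## IV. SIEVE BOUNDS

From now on, $0<\varepsilon<1/5$ is fixed and $K$ is a sufficiently large integer. Implied constants may depend on $\varepsilon$. Define

$$L=\log K,\quad X=K^3,\quad k=\lceil K^{1-\varepsilon}\rceil,\quad D=K^{2-\varepsilon},$$

$$z=\exp(L^{4/5}),\quad E=\exp(L^{9/10}),\quad\eta=\exp(-L^{1/10}).$$

The letter $\ell$ denotes a prime, and $\psi$ is the indicator function of the $z$-rough integers.

### A. Sieve Weights

We state two standard results for these parameters. The first handles primes below $z$.

*Theorem 3 (Fundamental lemma [15, Lemma 6.3]):* There are real numbers $\xi_f^\pm$ with $|\xi_f^\pm|\le1$, supported on squarefree $f\le E$ with all prime factors below $z$, for which the following hold.

i) The functions $\psi^\pm(a)=\sum_{f\mid a}\xi_f^\pm$ satisfy $\psi^-\le\psi\le\psi^+$.

ii) If $\rho$ is multiplicative and $0\le\rho(\ell)\le\min(7,\ell-1)$ for $\ell<z$, then

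$$\sum_f\xi_f^\pm\frac{\rho(f)}f=(1+O(\eta))\prod_{\ell<z}\Big(1-\frac{\rho(\ell)}\ell\Big).$$

The second handles primes in $[z,k)$. It applies because $\log D/\log k$ tends to $(2-\varepsilon)/(1-\varepsilon)>2$.

*Theorem 4 (Linear sieve [16, Chs. 11 and 12]):* There are real numbers $\lambda_d$ with $|\lambda_d|\le1$, supported on squarefree $d\le D$ with all prime factors in $[z,k)$, for which the following hold.

i) The function $\theta(a)=\sum_{d\mid a}\lambda_d$ is at most $1$, and is at most $0$ if $a$ has a prime factor in $[z,k)$.

ii) The sum $V=\sum_d\lambda_d/d$ satisfies $V\gg L^{-1}$.

In particular, $\psi(a)\theta(a)$ is at most the indicator function of the $k$-rough integers.

### B. A Lower Bound for Linear Polynomials

*Lemma 3:* Let $F_0,\ldots,F_6$ be integer linear polynomials, not necessarily distinct, with $k$-rough leading coefficients. Suppose no prime divides all values of $F=F_0\cdots F_6$. Let $J$ be an interval of length $|J|\ge2^{-21}K^2$. Then for $\gg|J|L^{-8}$ integers $m\in J$, the number $F_0(m)$ is $k$-rough and $F(m)$ is $z$-rough.

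*Proof:* The number of such $m$ is at least

$$\sum_d\lambda_d\sum_{m\in J,\ d\mid F_0(m)}\psi(F(m)).$$

Let $\rho(f)$ count the roots of $F$ modulo $f$, and let $\Pi=\prod_{\ell<z}(1-\rho(\ell)/\ell)$. We have $\rho(\ell)\le\min(7,\ell-1)$ for $\ell<z$, so $\Pi\gg L^{-7}$.

The condition $d\mid F_0(m)$ selects one residue class modulo $d$, and $d$ is $z$-rough. By Theorem 3, the inner sum is

$$(1+O(\eta))\,\Pi|J|/d+O(E^2).$$

Since $|J|/d\gg K^\varepsilon$, the first error term absorbs the second. The total is $\Pi|J|(V+O(\eta L))\gg|J|L^{-8}$. □

### C. A Mean Value Bound

The next lemma lets us pass from $z$-rough values to $k$-rough values. It applies the large sieve to the differences of two sequences, in the spirit of Balog and Sárközy [17].

*Lemma 4:* Let $I$ be a set of $X$ consecutive integers. Let $\mathcal Z$ be a multiset of $O(K)$ integers in $[0,K^5]$, each occurring at most four times. Then

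$$\sum_{y\in I}\Big|\sum_{Z\in\mathcal Z}\psi(y-Z)\big(\theta(y-Z)-V\big)\Big|\ll K^4L^{-100}.$$

*Proof:* We first replace $\psi$ by $\psi^+$. By Theorem 3 with $\rho=1$, the sum of $\psi^+-\psi$ over an interval of length $Y\ge K$ is $O(\eta Y)$. Also, $\psi^+-\psi$ is unchanged when its argument is multiplied by a $z$-rough integer. So, if $\lambda_d\ne0$, its sum over the multiples of $d$ in $I-Z$ is $O(\eta X/d)$. Summing over $d$ and $Z$ shows that the replacement costs $O(\eta LXK)$, which is acceptable.

Write $e(x)=e^{2\pi ix}$, and remove the absolute values by inserting signs $\sigma_y=\pm1$. Let

$$G(\alpha)=\sum_{y\in I}\sigma_ye(\alpha y),\qquad H(\alpha)=\sum_{Z\in\mathcal Z}e(-\alpha Z).$$

For coprime $f$ and $d$, we have

$$\mathbf 1_{f\mid a}\Big(\mathbf 1_{d\mid a}-\frac1d\Big)=\frac1{fd}\sum_{\substack{b\bmod fd\\ d\nmid b}}e\Big(\frac{ab}{fd}\Big).$$

We use this with $\xi_f^+\lambda_d\ne0$. The reduced denominator $r$ of $b/(fd)$ is then squarefree and shares a prime factor with $d$. Hence $z\le r\le DE$. The product $fd$ determines $f$ and $d$, so each reduced fraction with denominator $r$ receives total weight $O(L/r)$. The sum to be bounded is therefore

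$$\ll L\sum_{\substack{z\le r\le DE\\ r\text{ squarefree}}}\frac1r\sum_{\substack{b\bmod r\\ \gcd(b,r)=1}}|G(b/r)H(b/r)|.\tag{2}$$

Consider the terms with $R\le r<2R$, where $z\le R\le DE$. The large sieve inequality [15, Theorem 7.7] gives

$$\sum_{r,b}|G(b/r)|^2\ll(R^2+X)X.\tag{3}$$

An integer $a$ with $0<|a|\le K^5$ has $O(L)$ prime factors. So the number of its squarefree divisors below $2R$ is at most

$$(2R)^{1/4}\prod_{\ell\mid a}(1+\ell^{-1/4})\le(2R)^{1/4}\exp(O(L^{3/4}))\ll R^{1/3}.$$

Extending the sum over $b$ to all residues, and treating $Z=Z'$ and $Z\ne Z'$ separately, we obtain

$$\sum_{r,b}|H(b/r)|^2\le\sum_r r\cdot\#\{(Z,Z'):r\mid Z-Z'\}\ll R^2K+R^{4/3}K^2.\tag{4}$$

By (3), (4), and the Cauchy–Schwarz inequality, this range contributes to the double sum in (2)

$$\ll RK^2+K^{7/2}+R^{2/3}K^{5/2}+R^{-1/3}K^4.$$

As $z\le R\le K^{2-\varepsilon+o(1)}$, this is $O(K^4z^{-1/3})$. There are $O(L)$ ranges, and the lemma follows. □

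## V. CHOOSING THE PRIMES

Let $n$ be large, and let $K=\lfloor n^{1/5}/64\rfloor$. Thus $2^{30}K^5\le n<2^{30}(K+1)^5$.

### A. Primes for the Ingredients

*Lemma 5:* There are sets of primes $\mathcal P\subset(K,2K]$ and $\mathcal Q\subset(32K,64K]$ such that

i) every prime in $\mathcal P\cup\mathcal Q$ is congruent to $-1$ modulo $420$;

ii) $\gcd(h(p),h(q))=1$ for all $p\in\mathcal P$ and $q\in\mathcal Q$;

iii) $|\mathcal P||\mathcal Q|\gg K^2L^{-4}$.

*Proof:* Each of the two intervals contains $\gg K/L^2$ primes $p\equiv-1\pmod{420}$ for which $h(p)$ is $K^{1/5}$-rough. This is the standard lower bound from the linear sieve and the Bombieri–Vinogradov theorem [16]: the level of distribution is $K^{1/2-o(1)}$, and $1/2>2/5$.

Each such $h(p)$ has at most five prime factors, and so shares a factor with $O(K^{4/5})$ of the others. Hence $\gg K^2L^{-4}$ choices of $(p,q)$, one prime from each interval, have coprime $h(p)$ and $h(q)$.

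Color all primes red or blue, independently and uniformly at random. Among the primes just found, let $\mathcal P$ consist of those $p$ in the first interval for which $h(p)$ has only red prime factors. Let $\mathcal Q$ consist of those $q$ in the second for which $h(q)$ has only blue prime factors. Each coprime choice lies in $\mathcal P\times\mathcal Q$ with probability at least $2^{-10}$. So some coloring satisfies iii). □

For $\pi=(p,q)\in\mathcal P\times\mathcal Q$, define $M(\pi)=p^2q^2$ and

$$w_1(\pi)=1,\quad w_2(\pi)=p,\quad w_3(\pi)=q,\quad w_4(\pi)=p^2,\quad w_5(\pi)=p^2q.$$

Then $2^{10}K^4<M(\pi)\le2^{14}K^4$ and $w_i(\pi)\le256X$. We note two further facts.

a) An interval of length $O(X)$ contains $M(\pi)$ for only $O(K)$ elements $\pi$. Indeed, $pq$ determines $\pi$ and is confined to an interval of length $O(K)$.

b) For fixed $i$, the function $M-w_i$ takes each value at most four times. This is clear for $i=1$. Otherwise, the value is a multiple of a specified one of $p,q$, and that prime and the value determine the other prime. The value has at most four prime factors exceeding $K$.

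Call an integer *usable* if it is $k$-rough and lies in $[X,512X]$. Since $h(p)h(q)\le X$ and $h(p)q(q-1)\ge512X$, Theorem 2 and Lemma 1 give the following.

*Corollary 2:* Let $\pi\in\mathcal P\times\mathcal Q$. If $y-M(\pi)$ is usable, then there is a $\mathrm{TD}(k,y)$ with subdesigns of orders $w_1(\pi),\ldots,w_5(\pi)$.

### B. Primes for the Master Design

We need the following standard form of the prime number theorem. It is a consequence of the Vinogradov–Korobov zero-free region for the $L$-functions modulo $3$ (see [18, Ch. 9]).

*Theorem 5:* For $c\in\{1,2\}$, $x\ge2$, and real $\tau$ with $|\tau|\le x^2$,

$$\sum_{\substack{\ell\le x\\ \ell\equiv c\ (\mathrm{mod}\ 3)}}\ell^{-i\tau}\log\ell=\frac{x^{1-i\tau}}{2(1-i\tau)}+O\Big(\frac{x}{\log^5x}\Big).$$

Let $\nu\in\{0,1\}$ be the residue of $n$ modulo $2$. Choose $c\in\{1,2\}$ with $n-c-\nu\not\equiv0\pmod3$. Let $\mathcal T$ be the set of primes $t\equiv c\pmod3$ in $(2^{15}K,2^{21}K]$. For $t\in\mathcal T$, define

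$$\mathcal A_t=\{\pi\in\mathcal P\times\mathcal Q:\ 2X\le n/t-M(\pi)\le100X\}.$$

*Lemma 6:* $\sum_{t\in\mathcal T}|\mathcal A_t|\gg K^2L^{-5}$.

*Proof:* Fix a smooth nonzero function $g:\mathbb R\to[0,1]$ supported in $[1/400,1/200]$, and let

$$\Sigma=\sum_{\pi}\sum_{t\in\mathcal T}(\log t)\,g\Big(K\log\frac n{tM(\pi)}\Big).$$

If this value of $g$ is nonzero for a real $t$, then the bounds on $M(\pi)$ imply that $2^{15}K<t<2^{21}K$ and $2X\le n/t-M(\pi)\le100X$. It is therefore enough to show that $\Sigma\gg K^2L^{-4}$.

Let $\Sigma_0$ be obtained from $\Sigma$ by replacing $\sum_t(\log t)$ with $\frac12\int dt$. Each integral is $\gg1$, so $\Sigma_0\gg K^2L^{-4}$ by Lemma 5.

Write $g(v)=\int\hat g(\tau)e^{i\tau v}d\tau$, where $\hat g$ decays faster than any power. Then

$$\Sigma-\Sigma_0=\frac1K\int\hat g(\tau/K)\,n^{i\tau}\Delta(\tau)S_{\mathcal P}(\tau)S_{\mathcal Q}(\tau)\,d\tau.$$

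Here $S_{\mathcal P}(\tau)=\sum_{p\in\mathcal P}p^{-2i\tau}$, the sum $S_{\mathcal Q}$ is defined similarly, and

$$\Delta(\tau)=\sum_{t\in\mathcal T}t^{-i\tau}\log t-\frac12\int_{2^{15}K}^{2^{21}K}t^{-i\tau}dt.$$

The range $|\tau|>K^2$ contributes $O(1)$, by the decay of $\hat g$. For $|\tau|\le K^2$, Theorem 5 gives $\Delta(\tau)\ll KL^{-5}$.

By the mean value theorem for Dirichlet polynomials [15, Theorem 9.1], the integrals of $|S_{\mathcal P}|^2$ and $|S_{\mathcal Q}|^2$ over any interval of length $K$ are $O(K^2)$. Applying the Cauchy–Schwarz inequality on consecutive such intervals gives $\Sigma-\Sigma_0\ll K^2L^{-5}$. □

## VI. TRANSVERSAL DESIGNS OF ALL LARGE ORDERS

### A. A Suitable Decomposition of $n$

*Lemma 7:* We can write $n=mt+u$, with $t\in\mathcal T$, $m$ odd and positive, and $K^4\le u\le2^{15}K^4$, so that the following hold.

i) For each $i\in[5]$, there is $\pi_i\in\mathcal P\times\mathcal Q$ such that $m+w_i(\pi_i)-M(\pi_i)$ is usable.

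ii) If $n$ is even, then $u$ is $k$-rough.

iii) If $n$ is odd, then $m$ is $k$-rough, and $u-M(\pi_6)$ is usable for some $\pi_6\in\mathcal P\times\mathcal Q$.

*Proof:* For $t\in\mathcal T$, let $I_t$ be the set of integers in $(n/t-X,n/t]$. For an integer $u$, let

$$\mathcal B(u)=\{\pi\in\mathcal P\times\mathcal Q:\ \lfloor M(\pi)/X\rfloor=\lfloor u/X\rfloor-2\}.$$

For $m\in I_t$ and $u=n-mt$, define

$$C_i(t,m)=\sum_{\pi\in\mathcal A_t}\psi\big(m+w_i(\pi)-M(\pi)\big)\qquad(i\in[5]),$$

$$C_6(t,m)=\sum_{\pi\in\mathcal B(u)}\psi\big(u-\nu M(\pi)\big).$$

Each $C_i$ is $O(K)$, by fact a).

Let $F_0(m)=m$ if $n$ is odd, and $F_0(m)=n-mt$ if $n$ is even. Let $\Omega$ be the set of $(t,m)$ with $t\in\mathcal T$, $m\in I_t$, and $F_0(m)$ $k$-rough. Then $|\Omega|\ll K^4$.

We first show that the $C_i$ are often large simultaneously. Fix $t\in\mathcal T$, elements $\pi_1,\ldots,\pi_5\in\mathcal A_t$, and any $\pi_6\in\mathcal P\times\mathcal Q$. The condition $\pi_6\in\mathcal B(n-mt)$ defines an interval $J$ of values of $m$, of length $X/t\ge2^{-21}K^2$. On $J$ we have $0<n-mt<2^{15}K^4<tX$, so the integers of $J$ lie in $I_t$. Let

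$$F_i(m)=m+w_i(\pi_i)-M(\pi_i)\quad(i\in[5]),\qquad F_6(m)=n-mt-\nu M(\pi_6).$$

Note that $F_0=F_6$ when $n$ is even. We check that no prime $\ell$ divides all values of $F_0\cdots F_6$.

- For $\ell=2$, every $F_i(1)$ is odd.
- For $\ell\in\{3,5,7\}$, we have $M\equiv1$ and $w_i\equiv\pm1$ modulo $\ell$. So the only roots are $0$, $2$, and the root of $F_6$. This settles $\ell=5$ and $\ell=7$. For $\ell=3$, the residue $1$ is not a root, by the choice of $c$.
- For $\ell\ge11$ with $\ell\ne t$, there are at most seven roots.

The remaining prime $\ell=t$ is irrelevant: the proof of Lemma 3 uses the hypothesis only for $\ell<z$, and $t>k$. So the conclusion of Lemma 3 holds.

By Lemma 6 and Hölder's inequality, $\sum_t|\mathcal A_t|^5\gg K^6L^{-25}$. Summing over $t,\pi_1,\ldots,\pi_6$ now gives

$$\sum_{(t,m)\in\Omega}\ \prod_{i=1}^6C_i(t,m)\gg K^6L^{-25}\cdot K^2L^{-4}\cdot K^2L^{-8}=K^{10}L^{-37}.$$

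There are $O(K^4)$ terms, each $O(K^6)$. Hence the product is $\gg K^6L^{-37}$ on a set $\Omega'\subseteq\Omega$ of size $\gg K^4L^{-37}$. On $\Omega'$, we have

$$C_i(t,m)\gg KL^{-37}\qquad(i\in[6]).\tag{5}$$

In particular, $C_1>0$ forces $m$ to be odd, and $C_6>0$ forces $K^4\le u\le2^{15}K^4$.

We next discard the elements of $\Omega'$ that fail i). Suppose $(t,m)\in\Omega'$ fails it for the index $i$. Let $\mathcal Z$ be the multiset of values $M(\pi)-w_i(\pi)$, $\pi\in\mathcal A_t$. Every $m-Z$ lies in $[X,356X]$, so none of these numbers is $k$-rough. Thus $\sum_Z\psi(m-Z)\theta(m-Z)\le0$, and (5) gives

$$\Big|\sum_{Z\in\mathcal Z}\psi(m-Z)\big(\theta(m-Z)-V\big)\Big|\ge VC_i(t,m)\gg KL^{-38}.$$

Lemma 4 applies to $\mathcal Z$, by facts a) and b). It shows that this happens for $O(XL^{-62})$ values of $m$ for each $t$. So $O(K^4L^{-62})$ elements of $\Omega'$ fail i).

Condition ii), and the first half of iii), hold throughout $\Omega$. Finally, let $n$ be odd. The set $\mathcal B(u)$ is constant on each interval $[jX,(j+1)X)$, and is nonempty on $O(K)$ of these intervals. Also, $X<u-M(\pi)<3X$ for $\pi\in\mathcal B(u)$. Apply the preceding argument on each interval with $\mathcal Z=\{M(\pi):\pi\in\mathcal B(u)\}$. It shows that the elements of $\Omega'$ failing iii) give only $O(K^4L^{-62})$ values of $u$. Each value arises from at most five elements $(t,m)$, because $t$ is a prime factor of $n-u$ exceeding $K$, and $0<n-u<K^6$.

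Since $|\Omega'|\gg K^4L^{-37}$, some element of $\Omega'$ satisfies all the conditions. □

### B. Distributing the Weights

Fix a decomposition as in Lemma 7, and write $w_i=w_i(\pi_i)$.

*Lemma 8:* The integer $u$ is a sum of exactly $t-\nu$ terms from $\{w_1,\ldots,w_5\}$, with repetition allowed.

*Proof:* Since $m$ and $t$ are odd, $u\equiv t-\nu\pmod2$. Let $Y=(u-t+\nu)/2$ and $v_i=(w_i-1)/2$. It is enough to write $Y=\sum_{i=2}^5j_iv_i$ with integers $j_i\ge0$ and $\sum j_i\le t-\nu$. The remaining terms can then be taken to be $w_1=1$. We have

$$K/2\le v_2<K,\quad v_3<32K,\quad K^2/2\le v_4<2K^2,\quad16K^3\le v_5<128K^3.$$

Moreover, $\gcd(v_2,v_3)=1$ by Lemma 5.

Divide the positive integer $Y-v_2v_3$ by $v_5$, and divide the remainder by $v_4$. The quotients satisfy $j_5\le2^{10}K$ and $j_4\le256K$. What is left is

$$Y'=Y-j_5v_5-j_4v_4,\qquad v_2v_3\le Y'<34K^2.$$

Choose $0\le j_3<v_2$ with $j_3v_3\equiv Y'\pmod{v_2}$. Then $j_2=(Y'-j_3v_3)/v_2$ is an integer in $[0,68K]$. Hence $\sum j_i\le1349K<t-1$. □

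### C. The Construction

*Theorem 6:* For all sufficiently large $n$, there is a $\mathrm{TD}(k,n)$ with $k=\lceil\lfloor n^{1/5}/64\rfloor^{1-\varepsilon}\rceil$.

*Proof:* By Lemma 7 i) and Corollary 2, there is a $\mathrm{TD}(k,m+w_i)$ with a subdesign of order $w_i$, for each $i\in[5]$. Deleting the subdesign gives an $\mathrm{ITD}(k;m+w_i,w_i)$. A $\mathrm{TD}(k+1,t)$ exists because $t>k$ is prime.

If $n$ is even, then a $\mathrm{TD}(k,u)$ exists by Lemma 7 ii) and Lemma 1. Apply Theorem 1 with the $t$ weights from Lemma 8.

If $n$ is odd, then Lemma 7 iii) gives a $\mathrm{TD}(k,u)$ through Corollary 2, and a $\mathrm{TD}(k,m)$ through Lemma 1. The latter is an ingredient for weight zero. Apply Theorem 1 with the $t-1$ weights from Lemma 8 and one weight zero. □

## VII. SUMMARY

We collect the main results.

*Theorem 7:* Let $\varepsilon>0$.

i) For all sufficiently large $n$,
$$N(n)\ge n^{1/5-\varepsilon}.$$

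ii) For all sufficiently large $k$, a $\mathrm{TD}(k,n)$ exists for every $n\ge k^{5+\varepsilon}$.

iii) For all sufficiently large $n$, there is a permutation code of length $n$, distance $n-1$, and size at least $n^{6/5-\varepsilon}$.

Part i) follows from Theorem 6, and ii) restates it. Part iii) follows because $r$ MOLS of order $n$ give such a code of size $rn$ [2].

## VIII. CONCLUSION

We have raised the exponent in the general lower bound for $N(n)$ from $1/14.3$ to $1/5-\varepsilon$. The recursive step is the familiar one of placing small optimal codes on the blocks of a design. The gain has two sources. The twisted cubic construction gives ingredients of order about $k^4$ with a hole of freely chosen order. The mean value bound then supplies five compatible ingredients at once, with only a linear sieve needed for the large primes.

Two limitations remain:

i) we have not computed how large $n$ must be;

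ii) the exponent $1/5$ is the limit of this particular construction, because Theorem 2 needs $p^2q^2\ge k^4$ and Theorem 1 needs $t\ge k$.

Corollary 1 already gives incomplete designs with about $\sqrt n$ groups. Comparable designs with other hole sizes would be a natural next step toward the question of Erdős.
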